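\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,stmaryrd}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bO}{\mathbb{O}}
\newcommand{\w}{\mathbf{w}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\TT}{\mathfrak{T}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\cC}{\mathcal{C}}
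\newcommand{\fGC}{\widetilde{\mathcal{GC}}}
\newcommand{\lt}{\widetilde{\lambda}}
\newcommand{\HFLm}{\mathrm{HFL}^-}
\newcommand{\HFLh}{\widehat{\mathrm{HFL}}}
\newcommand{\HFh}{\widehat{\mathrm{HF}}}
\newcommand{\Spinc}{\mathrm{Spin}^c}
\newcommand{\xistd}{\xi_{\mathrm{std}}}
\newcommand{\slk}{\mathit{sl}}
\newcommand{\tb}{\mathit{tb}}

\title{GRID invariants and non-decomposable Lagrangian cobordisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the GRID invariants of Legendrian links and their spectral refinements obstruct Lagrangian cobordisms in the symplectization of the standard $\R^3$, with no assumption of decomposability, regularity, genus, or exactness. We ask only that each component of the cobordism reach the positive end. More generally, the transverse invariant in link Floer homology is natural under symplectic link cobordisms of this kind in every strong symplectic cobordism. In particular, the Ozsv\'ath--Szab\'o contact invariant is natural under strong symplectic cobordisms, which answers a question of Hedden and Tovstopyat-Nelip.
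\end{abstract}

\maketitle

\section{Introduction}

Given Legendrian links $\Lambda_-$ and $\Lambda_+$ at the two ends of a symplectic cobordism, one would like to know whether some Lagrangian surface joins them. In the symplectization of $(\R^3,\xistd)$, Chantraine \cite{Cha} shows that such a surface $L$ forces
\[
\tb(\Lambda_+)-\tb(\Lambda_-)=-\chi(L),\qquad r(\Lambda_+)=r(\Lambda_-).
\]
Knot Floer homology contains finer invariants: the GRID invariants \cite{OST}, the LOSS invariant \cite{LOSS}, and the BRAID invariant \cite{BVV}, which identifies the other two. These have long been expected to behave well under Lagrangian cobordism; see \cite[Section~1]{BVV}.

The results in this direction all restrict the cobordism. Baldwin, Lidman, and Wong \cite{BLW} prove that the GRID invariants obstruct \emph{decomposable} cobordisms, those assembled from isotopies, pinches, and births. Jubeir, Petkova, Schwartz, Winkeler, and Wong \cite{JPSWW} extend this to the spectral GRID invariants, and \cite{LOPS} extends it to the double-point enhanced ones. Golla and Juh\'asz \cite{GJ} treat regular concordances, and Juh\'asz, Miller, and Zemke \cite{JMZ} treat ascending surfaces with positive critical points in Weinstein cobordisms. Baldwin and Sivek \cite{BS18,BS21} need no such structure, but their obstruction concerns genus zero and the vanishing of the hat invariant. These restrictions matter, since non-decomposable and even non-regular cobordisms exist \cite{DG,Gol,Gua}.

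In this article we remove them. Links are oriented and non-empty throughout. A \emph{cap} of a cobordism is a component that misses the positive end. Connected cobordisms and decomposable cobordisms have no caps.

\subsection{Obstructions}

A grid diagram $\G$ for a Legendrian link $\Lambda$ determines a filtered complex $\fGC(\G)$ and two generators $\x^\pm(\G)$. These define classes $\lt^\pm_1$ on the first page of the spectral sequence $(E^i,d^i)$ of $\fGC(\G)$. As long as $d^i\lt_i^\pm=0$, one sets $\lt^\pm_{i+1}=[\lt^\pm_i]$. The first $i$ with $d^i\lt^\pm_i\neq0$ is called $n^\pm\in\Z_{>0}\cup\{\infty\}$. By \cite{JPSWW}, the numbers $n^\pm$ and the vanishing of $\lt_i^\pm$ depend only on $\Lambda$.

\begin{theorem}\label{thm:cob}
Let $\Lambda_-$ and $\Lambda_+$ be Legendrian links in $(\R^3,\xistd)$. Assume that, for one of the signs $\circ\in\{+,-\}$,
\begin{itemize}
\item $n^\circ(\Lambda_+)>n^\circ(\Lambda_-)$; or
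\item $\lt^\circ_i(\Lambda_+)=0$ and $\lt^\circ_i(\Lambda_-)\neq0$ for some $i\leq\min\{n^\circ(\Lambda_-),n^\circ(\Lambda_+)\}$.
\end{itemize}
Then there is no Lagrangian cobordism without caps, exact or not, from $\Lambda_-$ to $\Lambda_+$.
\end{theorem}

For decomposable cobordisms, this is the main theorem of \cite{JPSWW}. In positive genus, it is new already for $i=1$.

\subsection{Functoriality}

Theorem~\ref{thm:cob} is a consequence of the next statement, in which $\llbracket M,A\rrbracket$ shifts the Maslov grading and the Alexander filtration upward, and $|\Lambda|$ is the number of components of $\Lambda$.

\begin{theorem}\label{thm:grid}
Let $L$ be a Lagrangian cobordism without caps from $\Lambda_-$ to $\Lambda_+$ in the symplectization of $(\R^3,\xistd)$, and let $\G_\pm$ be grid diagrams for $\Lambda_\pm$. For each $\circ\in\{+,-\}$, there is a filtered chain map
\[
\Psi^\circ\colon\fGC(\G_+)\to\fGC(\G_-)\left\llbracket-\chi(L),\frac{|\Lambda_+|-|\Lambda_-|-\chi(L)}{2}\right\rrbracket
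\]
that sends $\lt_i^\circ(\G_+)$ to $\lt_i^\circ(\G_-)$ for all $i\leq n^\circ(\Lambda_+)$.
\end{theorem}

The maps come from Zemke's link cobordism maps \cite{Zem}, and the natural setting for the proof is much wider. A transverse link $T\subset(Y,\xi)$ with basepoints, written $\bT$, has an invariant $\TT(\bT)$ in the minus version of link Floer homology \cite{BVV,JMZ}. Zemke's maps depend on a decoration of the surface. We call a decoration \emph{rooted} if each component of its $\w$-region is a disk containing exactly one basepoint of the positive end. Such decorations exist whenever there are no caps. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $(W,\omega)$ be a strong symplectic cobordism from $(Y_-,\xi_-)$ to $(Y_+,\xi_+)$, with canonical $\Spinc$ structure $\fk$. Let $\Sigma\subset W$ be a symplectic cobordism without caps between null-homologous transverse links $T_\pm\subset Y_\pm$. Then, for every rooted decoration of $\Sigma$,
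\[
F_{W,\Sigma,\fk}(\TT(\bT_+))=\TT(\bT_-)
\]
in the minus version of link Floer homology, and hence in the hat version.
\end{theorem}

If $W$ is a Liouville cobordism, then $\Sigma$ cannot have caps, by Stokes' theorem. The invariant of a Legendrian link is that of its positive transverse push-off, and we obtain:

\begin{corollary}\label{cor:lag}
The conclusion of Theorem~\ref{thm:main} holds for Lagrangian cobordisms without caps between null-homologous Legendrian links, in any strong symplectic cobordism.
\end{corollary}

\begin{corollary}\label{cor:contact}
For every strong symplectic cobordism $W$ from $(Y_-,\xi_-)$ to $(Y_+,\xi_+)$ and every path $\gamma$ joining its ends, the map $\widehat F_{W,\gamma,\fk}\colon\HFh(-Y_+)\to\HFh(-Y_-)$ sends $c(\xi_+)$ to $c(\xi_-)$.
\end{corollary}

Hedden and Tovstopyat-Nelip prove Corollary~\ref{cor:contact} for Stein cobordisms and ask about strong ones \cite[Theorem~1.3 and Question~1.4]{HT}; the question is recorded as open in \cite{Iid}. The analogue in monopole Floer homology is due to Echeverria \cite{Ech}. We use no gauge theory.

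\begin{remark}
We work over $\F=\Z/2$, and we say nothing about cobordisms with caps. In the decomposable case, \cite{JPSWW} gives a single combinatorial map for both signs. We do not claim that $\Psi^+=\Psi^-$, or that either equals that map.
\end{remark}

\subsection{Strategy}

Rather than cut $\Sigma$ into pieces, we enlarge it. Donaldson's method \cite{Don}, in the relative form of Mohsen \cite{Moh}, gives a second symplectic surface $D$ such that $\Sigma\cup D$ meets each end in the binding of an open book. The argument at the ends adapts that of Giroux and Mohsen \cite{Gir}. The invariant of a binding spans an extremal Alexander grading, so the map of $\Sigma\cup D$ preserves $\TT$ up to a scalar $\epsilon\in\F$. We prove that $\epsilon=1$ and then forget $D$. Extracting contact invariants from an extremal grading goes back to \cite{OS05,BVV}, and controlling a filtration by a surface is in the spirit of \cite{HR}.

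When $Y_-$ is fillable, $\epsilon=1$ follows from known non-vanishing results. In general, we extend $W$ so that it can be cut again along a fillable manifold.

\subsection{Effectiveness}

For every $g\geq0$, \cite{BLW} gives Legendrian knots for which the classical invariants and the smooth topology allow a cobordism of genus $g$, but the GRID invariants exclude a decomposable one. By Theorem~\ref{thm:cob}, no connected Lagrangian cobordism exists in these cases. The higher invariants also give new obstructions in genus zero.

\begin{example}
The knot $m(10_{140})$ has Legendrian representatives $\Lambda_1$, $-\Lambda_1$, and $\Lambda_2$, for which \cite[Section~1.5]{JPSWW} computes $(n^+,n^-)$ to be $(1,\infty)$, $(\infty,1)$, and $(1,1)$. Hence there is no Lagrangian concordance from $\Lambda_2$ to $\pm\Lambda_1$, and none in either direction between $\Lambda_1$ and $-\Lambda_1$. All the classes $\lt_1^\pm$ are non-zero here, so the obstruction of \cite{BS18,BS21} does not apply.
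\end{example}

\subsection{Organization}

Section~\ref{sec:prelim} collects the results that we quote. Section~\ref{sec:divisor} constructs $D$, and Section~\ref{sec:bindings} proves Theorem~\ref{thm:main} for bindings. In Section~\ref{sec:obstr} we forget $D$ and prove the statements above. Sections~\ref{ssec:nocaps}, \ref{ssec:model}, and \ref{ssec:general} are not needed for Theorems~\ref{thm:cob} and \ref{thm:grid}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Symplectic and Lagrangian cobordisms}\label{ssec:cobordisms}

Contact manifolds are closed, connected, and non-empty. A \emph{strong cobordism} is a compact, connected symplectic $4$-manifold $(W,\omega)$ with $\partial W=-Y_-\sqcup Y_+$, such that $\omega=d(e^t\alpha_\pm)$ on collars of the ends, for contact forms $\alpha_\pm$. A \emph{Lagrangian cobordism} is an oriented, properly embedded Lagrangian surface that is cylindrical over Legendrian links in the collars. A \emph{symplectic cobordism} from $K_-$ to $K_+$ is a properly embedded symplectic surface $S$, transverse to $\partial W$, whose boundary is $-K_-\sqcup K_+$ for positively transverse links $K_\pm$. A \emph{binding} is the binding of an open book supporting the contact structure.

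Attaching pieces of symplectizations to $W$ changes none of the Floer-theoretic data. In this way we can make $S$ cylindrical near its ends. Indeed, $S$ is there the trace of a family $K_t$ of transverse links, and the trace of $K_{f(t)}$ is symplectic whenever $0\leq f'\leq1$, because the condition is affine in $f'$. Once $S$ is cylindrical, further collars replace $\alpha_\pm$ by constant multiples of any prescribed contact forms for $\xi_\pm$.

Given Seifert surfaces $Q_\pm$ for $K_\pm$, put $\widehat S=Q_-\cup S\cup-Q_+$. Splitting $TW|_S$ into the tangent and normal bundles of $S$ gives the adjunction formula
\begin{equation}\label{eq:adj}
\slk_{Q_+}(K_+)-\slk_{Q_-}(K_-)=-\chi(S)+\langle c_1(\fk),\widehat S\rangle-\widehat S\cdot\widehat S.
\end{equation}

The following is well known; compare \cite{Eli} and \cite[Proposition~2.11]{BD}.

\begin{lemma}\label{lem:push}
A Lagrangian cobordism $L$ without caps has a small perturbation that is a symplectic cobordism between the positive transverse push-offs of its ends.
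\end{lemma}

\begin{proof}
Near $\Lambda_\pm=\{p=z=0\}$, write $\alpha_\pm=dz-p\,dq$, with $q$ increasing along $\Lambda_\pm$. If $c_+\gg c_->0$, the $1$-form $c_\pm e^tdq$, defined near $\partial L$, has positive integral over the boundary of each component. It therefore extends to a form $\beta$ on $L$ with $d\beta>0$. Choose a vector field $X$ with $(\iota_X\omega)|_L=\beta$ that equals $-c_\pm\partial_p$ near $\partial L$. Its time-$\varepsilon$ flow pulls $\omega$ back to $\varepsilon\,d\beta+O(\varepsilon^2)$ on $L$, and moves $\Lambda_\pm$ to its positive push-off.
\end{proof}

\subsection{Link Floer homology}

We follow the conventions of \cite{JMZ}. For a multi-pointed link $\bK=(K,\w,\z)$ in $Y$, put $n(\bK)=|\w|$. Let $\cC(\bK)$ be the link Floer complex of $(-Y,-\bK)$ over $\F[u,v]$, where $u$ counts $\w$ and $v$ counts $\z$. Setting $u=0$, or $u=v=0$, and summing over $\Spinc$ structures gives the homology groups $\HFLm(\bK)$ and $\HFLh(\bK)$. One may also use different variables $v$ for different components. A Seifert surface $Q$ determines a symmetric Alexander grading $A_Q$, which we normalize so that $v$ has degree $-1$.

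A \emph{decoration} divides a link cobordism $S\subset W$ into regions $S_\w$ and $S_\z$ containing the corresponding basepoints. Turning $W$ around, Zemke defines chain maps
\[
F_{W,S,\fs}\colon\cC(\bK_+)\to\cC(\bK_-),\qquad\fs\in\Spinc(W).
\]
We omit $\fs$ when it is $\fk$. We use three properties of these maps.

\smallskip\noindent\textbf{Composition} \cite[Theorems~A and B]{Zem}. The maps are diffeomorphism invariants up to homotopy. A composite of two of them is the sum of the maps of the glued cobordism, over all $\Spinc$ structures with the given restrictions. The sum has at most one term if $H^1$ of one piece surjects onto $H^1$ of the separating hypersurface.

\smallskip\noindent\textbf{Grading} \cite[Theorem~1.4]{ZemGr}. The map $F_{W,S,\fs}$ changes the Alexander grading by
\begin{equation}\label{eq:shift}
\tfrac12\bigl(\widehat S\cdot\widehat S-\langle c_1(\fs),\widehat S\rangle+\chi(S_\z)-\chi(S_\w)\bigr).
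\end{equation}
For a rooted decoration, $\chi(S_\w)=n(\bK_+)$ and $\chi(S_\z)=\chi(S)+n(\bK_-)$. If \eqref{eq:adj} holds, it follows that $F_{W,S}$ has degree $a_{Q_-}(\bK_-)-a_{Q_+}(\bK_+)$, where
\[
a_Q(\bK)=\tfrac12\bigl(\slk_Q(K)+n(\bK)\bigr).
\]

\smallskip\noindent\textbf{Reduction} \cite[Theorem~C and Corollary~D]{Zem}. At $v=1$, the map becomes the graph cobordism map of the ribbon surface $S_\w$. For $w\in\w$, let $\pi_w\colon\HFLm(\bK)\to\HFh(-Y)$ set $v=1$ and apply free destabilization at the other points of $\w$. If the decoration is rooted and $\gamma\subset S_\w$ joins $w_-\in\w_-$ to $w_+\in\w_+$, then
\begin{equation}\label{eq:reduce}
\pi_{w_-}\circ F_{W,S,\fs}=\widehat F_{W,\gamma,\fs}\circ\pi_{w_+}.
\end{equation}
Indeed, the ribbon surface on either side is a strip along $\gamma$ together with one half-disk at each other point of $\w_+$.

\subsection{The transverse and GRID invariants}\label{ssec:transverse}

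A multi-pointed transverse link has a natural invariant $\TT(\bK)\in\HFLm(\bK)$ in the $\Spinc$ structure of $\xi$ \cite{BVV,JMZ}. Suppose that $K$ is a closed braid in a supporting open book and meets two pages $P_{1/2}$ and $P_0$ in $\w$ and $\z$. Then $\TT(\bK)$ is represented by a distinguished generator $\x\subset P_{1/2}$ of the \emph{BRAID diagram} on $P_{1/2}\cup-P_0$. Every transverse link can be braided, and positive Markov stabilization adds strands to any chosen component. So this description applies whenever each component carries enough basepoints.

By \cite[Theorem~1.2]{JMZ}, the map of an ascending surface with positive critical points in a Weinstein cobordism, summed over $\Spinc$ structures, preserves $\TT$ if the decoration is $\w$-anti-arboreal. (This is a Morse-theoretic form of being rooted.) We need only the following cases, and refer to them as \emph{elementary naturality}:
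\begin{itemize}
\item cylinders on which $\w$-strips branch or end as one moves down;
\item births of split unknots with $\slk=-1$;
\item additions of positive half-twists to a braid; and
\item Weinstein $2$-handles attached away from the link.
\end{itemize}

\begin{lemma}\label{lem:basic}
If $K$ is null-homologous, then $\TT(\bK)$ lies in $A_Q$-grading $a_Q(\bK)$, and $\pi_w\TT(\bK)=c(\xi)$.
\end{lemma}

\begin{proof}
For doubly pointed knots, see \cite[Theorem~1.6]{OSt} and the proof of \cite[Theorem~1.2]{LOSS}. In general, adding positive half-twists gives a cobordism in $[0,1]\times Y$ from $\bK$ up to a doubly pointed knot. It satisfies \eqref{eq:adj}, and its map preserves $\TT$ by elementary naturality. Now apply \eqref{eq:shift} and \eqref{eq:reduce}, recalling that $c(\xi)$ is unchanged when the basepoint moves \cite{HT}.
\end{proof}

\begin{lemma}\label{lem:top}
If $K$ is a binding with page $P$, then the summand of $\HFLm(\bK)$ in $A_P$-grading $a_P(\bK)$ is $\F$, generated by $\TT(\bK)$. The same holds with several variables $v$, and identifying the variables is an isomorphism on this summand.
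\end{lemma}

\begin{proof}
We have $\slk_P(K)=-\chi(P)$. Since $K$ is fibered, $\HFLh(\bK)$ vanishes above the grading $\frac12(n(\bK)-\chi(P))=a_P(\bK)$ and has rank one there \cite{OS05,Juh}. Every variable lowers the grading, so the minus and hat groups agree in this grading. The image of $\TT(\bK)$ in $\HFLh(\bK)$ is non-zero by Tovstopyat-Nelip \cite{Tov}, who extends \cite{VV,EV}.
\end{proof}

We call this summand the \emph{top grading}.

Finally, let $\G$ be a grid diagram for $\Lambda$, and let $T$ be the positive push-off of $\Lambda$. With the $X$'s as $\w$ and the $O$'s as $\z$, the complex $\fGC(\G)$ is the link Floer complex at $u=1$ and $v=0$, filtered by $A$. In \cite[Sections~6--8]{BVV}, the classes $[\x^+(\G)]$ and $\TT(\bT)$ are identified by a bigraded isomorphism. This isomorphism and its inverse are composed of the maps of Heegaard moves, including the inclusions and projections attached to index $0/3$ stabilizations. At $v=0$ these maps are also defined with $\w$ unblocked, and they are filtered. So we have the following.

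\begin{proposition}[\cite{BVV}]\label{prop:bvv}
There are filtered chain maps in both directions between $\fGC(\G)$ and $\cC(\bT)|_{u=1,v=0}$ that interchange $\lt_1^+(\G)$ and the image of $\TT(\bT)$ in $\HFLh(\bT)$. They respect the bigradings, normalized so that $\x^+(\G)$ and $\TT(\bT)$ have the same bidegree.
\end{proposition}

\section{Completing a cobordism}\label{sec:divisor}

This section proves the geometric half of Theorem~\ref{thm:main}.

\begin{proposition}\label{prop:divisor}
Let $\Sigma\subset W$ be a symplectic cobordism between null-homologous links $T_\pm$. After attaching collars and slightly perturbing $\omega$, there is a symplectic cobordism $D$ without caps, from a link $B_-$ to a link $B_+$, such that
\begin{itemize}
\item $D$ meets $\Sigma$ transversely and positively, in interior points; and
\item $T_-\cup B_-$ and $T_+\cup B_+$ are bindings.
\end{itemize}
\end{proposition}

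\subsection{Quantitative transversality}

Fix a compatible almost complex structure $J$ and a Hermitian line bundle $\mathcal L$ with curvature $-2\pi i\omega$. Call a section $s$ of $\mathcal L^k$ \emph{$M$-bounded} if
\[
|\nabla^js|\leq Mk^{j/2},\qquad|\nabla^j\bar\partial s|\leq Mk^{j/2}\qquad(0\leq j\leq2).
\]
Call it \emph{$\eta$-transverse} along a submanifold $X$ if, at each point of $X$ where $|s|<\eta$, the map $\nabla s|_{TX}$ has a right inverse of norm at most $(\eta\sqrt k)^{-1}$.

\begin{theorem}[Mohsen {\cite[Section~1]{Moh}}]\label{thm:mohsen}
Let $X$ be a compact submanifold, and let $M,\varepsilon>0$. There is $\eta>0$ such that, for all large $k$, every $M$-bounded section of $\mathcal L^k$ becomes $\eta$-transverse along $X$ after adding an $\varepsilon$-bounded section.
\end{theorem}

The ambient manifold need not be compact, and $X$ may have boundary.\footnote{The case with boundary follows from the closed one. Multiply the ambient manifold by $\CC$ and the section by the Gaussian section. Apply the theorem to a closed submanifold of the same dimension containing $X\times\{0\}$, such as the double of a slight enlargement of $X$. Then restrict to $0\in\CC$.} Since transversality survives perturbations that are small compared with $\eta$, the theorem can be applied to finitely many submanifolds in turn.

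Attach collars so that $\Sigma$ is cylindrical on $[0,1]\times Y_-$ and $[-2,0]\times Y_+$, and $T_\pm$ consists of orbits of the Reeb field $R$ of $\alpha_\pm$. Perturb $\omega$ away from the collars so that its class in $H^2(W,\partial W;\R)$ is rational, and rescale so that it is integral. Then $\mathcal L$ exists and can be trivialized over the collars, with connection $d-2\pi ie^t\alpha_\pm$. Choose $J$ so that $\Sigma$ is $J$-holomorphic, and so that $J\xi_\pm=\xi_\pm$ and $J\partial_t=R$ on the collars.

Theorem~\ref{thm:mohsen} now gives constants $M$ and $\eta$ and, for each large $k$, an $M$-bounded section $s$ that is $\eta$-transverse along each of
\[
W,\qquad\Sigma,\qquad Y_\pm,\qquad Y'=\{-2\}\times Y_+,\qquad T_\pm.
\]
Put $D=s^{-1}(0)$ and $B_\pm=D\cap Y_\pm$. Where $|s|<\eta$, we have $|\bar\partial s|\leq M\ll\eta\sqrt k$. Hence $D$ is symplectic. Also $\nabla s|_{T\Sigma}$ preserves orientation at such points, so $D$ meets $\Sigma$ transversely and positively. Transversality along the curve $T_\pm$ means that $|s|\geq\eta$ on it.

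On $Y_\pm$ and $Y'$, the map $\nabla s$ is nearly complex linear and $\xi$ is the complex part of the tangent space. By \cite[Section~2.1]{Moh}, wherever $|s|<\eta$ the map $\nabla s|_\xi$ is an orientation-preserving isomorphism whose inverse has norm at most $2(\eta\sqrt k)^{-1}$. In particular, $D$ meets these hypersurfaces in positively transverse links.

\subsection{The open books}

\begin{lemma}\label{lem:openbook}
For large $k$, the links $T_\pm\cup B_\pm$ and $D\cap Y'$ are bindings.
\end{lemma}

\begin{proof}
We drop the subscript $\pm$. The constants $c,M>0$ below do not depend on $k$. Since $T$ is null-homologous, it is the oriented, transversely cut out zero set of a function $f\colon Y\to\CC$. (For $Y'$, take $T=\emptyset$ and $f=1$.) Regard $s$ as a function, and put
\[
r=|s|,\qquad\theta=\arg(fs),\qquad K=T\cup B.
\]
The function $fs$ vanishes transversely along $K$. We look for a Reeb field tangent to $K$ on which $d\theta$ is positive.

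We have $ds(R)=2\pi iks+\nabla_Rs$. Also $d\arg f(R)$ is bounded, because $R$ is tangent to $T$. Therefore
\begin{equation}\label{eq:reeb}
d\theta(R)\geq2\pi k-M\sqrt k/r-M\qquad\text{on }Y\setminus K.
\end{equation}
The set $\{r\leq\eta/2\}$ is at distance at least $c/\sqrt k$ from $T$, so $|d\arg f|\leq M\sqrt k$ on it. There we also have $|dr|\leq M\sqrt k$ and $(dr\wedge d\arg s)|_\xi\geq(2ck/r)\,d\alpha|_\xi$. So there is $r_0\in(0,\eta/2]$, independent of $k$, with
\begin{equation}\label{eq:bracket}
(dr\wedge d\theta)|_\xi\geq(ck/r)\,d\alpha|_\xi\qquad\text{on }\{0<r\leq r_0\}.
\end{equation}

The contact vector field $X_H$ with $\alpha(X_H)=H$ satisfies
\[
d\theta(X_H)=H\,d\theta(R)+\frac{(dH\wedge d\theta)|_\xi}{d\alpha|_\xi}.
\]
Let $H_1=\rho(r)$, where $\rho$ is non-decreasing, equals $r^2$ on $[0,r_0/2]$, and is constant on $[r_0,\infty)$. The second term is then non-negative. Where $r\geq r_0/2$, the first term exceeds $1$ for large $k$, by \eqref{eq:reeb}. Where $r\leq r_0/2$, the sum is at least $2ck-M\sqrt k\,r-Mr^2$, by \eqref{eq:reeb} and \eqref{eq:bracket}. Thus $d\theta(X_{H_1})\geq1$ on $Y\setminus K$. Moreover, $X_{H_1}$ vanishes on $B$ and is tangent to $T$.

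Since $K$ is transverse, there is a function $H_0>0$ with $X_{H_0}$ tangent to $K$. Then $d\theta(X_{H_0})$ is bounded. For small $\delta>0$, the field $X_{H_1}+\delta X_{H_0}$ is tangent to $K$, and $d\theta$ is positive on it. It is the Reeb field of $\alpha/(H_1+\delta H_0)$. Hence $\theta$ defines an open book supporting $\xi$. Its binding is non-empty, since otherwise $d\theta\wedge d(\alpha/(H_1+\delta H_0))$ would be an exact volume form.
\end{proof}

\subsection{Absence of caps}\label{ssec:nocaps}

For a Liouville cobordism, the next lemma is immediate from Stokes' theorem. In general we adapt Donaldson's proof of the Lefschetz hyperplane theorem \cite{Don}.

\begin{lemma}\label{lem:nocaps}
For large $k$, the surface $D$ has no caps.
\end{lemma}

\begin{proof}
Let $W_0$ be the complement of $[0,1)\times Y_-$ and $(-1,0]\times Y_+$. Choose $\rho\colon W\to[0,1]$ equal to $0$ on $W_0$ and to $1$ on $\partial W$, and $c>0$ with $c|d\rho|\leq1/2$. On $W\setminus D$, put
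\[
\psi=\log|s|+c\sqrt k\,\rho.
\]
Where $|s|<\eta$, we have $\bigl|d\log|s|\bigr|\geq\sqrt k$, both on $W$ and along $\partial W$. So neither $\psi$ nor $\psi|_{\partial W}$ has critical points there.

Where $|s|\geq\eta$, write $\nabla s/s=d\log|s|+i\beta$. Then $d\beta=-2\pi k\omega$. The form $\beta+d\log|s|\circ J$ is linear in $\bar\partial s/s$, so its derivative is $O(\sqrt k)$. Hence
\[
-d(d\psi\circ J)=-2\pi k\omega+O(\sqrt k).
\]
At a critical point, the Hessian of $\psi$ thus has negative trace on every complex line. After a small perturbation, $\psi$ is Morse and all its indices are at least $2$.

The set $E=D\cup\{\psi\leq\log2M\}$ contains $W_0$. For large $k$, it meets $\partial W$ only where $|s|<\eta$. So $E$ is obtained from a tubular neighborhood of $D$ by attaching handles of index at least $2$, and $\pi_0(D)\to\pi_0(E)$ is a bijection. Since $W_0$ is connected, at most one component $D_0$ of $D$ meets it.

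By Lemma~\ref{lem:openbook}, $D$ meets $Y'\subset W_0$, so $D_0$ does. Stokes' theorem, applied to the part of $D_0$ in $[-2,0]\times Y_+$, shows that $D_0$ reaches $Y_+$. Every other component lies in a collar, and reaches $Y_+$ by Stokes' theorem again.
\end{proof}

This completes the proof of Proposition~\ref{prop:divisor}.

\section{Cobordisms between bindings}\label{sec:bindings}

Let $S\subset W$ be a symplectic cobordism with a rooted decoration, from a binding $K_-$ to a null-homologous link $K_+$. By Lemma~\ref{lem:basic} and the grading formula, $F_{W,S}(\TT(\bK_+))$ lies in the top grading. So Lemma~\ref{lem:top} gives
\begin{equation}\label{eq:epsilon}
F_{W,S}(\TT(\bK_+))=\epsilon(W,S)\,\TT(\bK_-)
\end{equation}
for a unique $\epsilon(W,S)\in\F$.

\begin{theorem}\label{thm:bindings}
If $K_+$ is also a binding, then $\epsilon(W,S)=1$.
\end{theorem}

\subsection{Fillable negative ends}

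\begin{proposition}\label{prop:fillable}
If $(Y_-,\xi_-)$ is strongly fillable, then $\epsilon(W,S)=1$, whether or not $K_+$ is a binding.
\end{proposition}

\begin{proof}
By \eqref{eq:reduce} and Lemma~\ref{lem:basic}, it is enough to show that $\widehat F_{W,\gamma,\fk}(c(\xi_+))\neq0$. If $W$ is a blow-up of $[0,1]\times S^3$ with its standard contact ends, the map is an isomorphism by the blow-up formula \cite{OS06}, and we are done.

In general, we follow the proof of \cite[Theorem~2.13]{Ghi}. Let $V_-$ be a strong filling of $Y_-$. By \cite[Lemma~2.12]{Ghi}, $Y_+$ has a concave filling $V_+$ with $b_2^+>1$, whose mixed map in the canonical $\Spinc$ structure sends the top generator of $\mathrm{HF}^-(S^3)$ to $c^+(\xi_+)$. Let $X=V_-\cup W\cup V_+$, a closed symplectic manifold. By the composition law, the coefficient of the bottom generator of $\mathrm{HF}^+(S^3)$ in $F^+_{V_-,\fk}F^+_{W,\fk}(c^+(\xi_+))$ is a sum of Ozsv\'ath--Szab\'o invariants $\Phi_{X,\fs}$. The sum is over those $\fs$ for which $\fs-\fk$ is Poincar\'e dual to a surface in $Y_-\sqcup Y_+$.

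As $\omega$ is exact on $Y_\pm$, all these $\fs$ satisfy $c_1(\fs)\cdot[\omega]=c_1(\fk)\cdot[\omega]$. By \cite[Theorem~1.1]{OS04}, $\Phi_{X,\fk}=1$, and $\fk$ is the only such structure with non-zero invariant. So $F^+_{W,\fk}(c^+(\xi_+))\neq0$, and the claim for $\HFh$ follows.
\end{proof}

\subsection{Neighborhoods of caps}\label{ssec:model}

The construction below is a relative form of the convex plumbings of \cite{GS,GM}.

Let $K\subset Y$ be a binding, with page $P$, monodromy $\phi$, and fibration $\theta$. By the Thurston--Winkelnkemper construction and \cite{Gir}, after an isotopy of the open book preserving $K$, there is a contact form $\alpha$ for $\xi$ with two properties. Its Reeb field $R$ is positively transverse to the pages. Near each component of $K$, it equals $(a-y)\,d\sigma+y\,d\theta$, where $a>0$, $\sigma$ is a coordinate along $K$, and $(\sqrt{2y},\theta)$ are polar coordinates. We call such a form \emph{normal}. Putting $x=e^t(a-y)$ and replacing $y$ by $e^ty$, we get coordinates near $\R\times K$ in which
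\[
e^t\alpha=x\,d\sigma+y\,d\theta,\qquad e^t=(x+y)/a.
\]

Let $C$ be a compact, connected surface with $\partial C=-K$, with an area form $\omega_C$ equal to $dx\wedge d\sigma$ near $\partial C$. Let $p\colon E\to C$ be a Hermitian line bundle, trivialized near $\partial C$, with relative Euler number $-m<0$. Let $y$ be half the squared norm on $E$, and let $\Theta$ be a connection form equal to $d\theta$ near $\partial C$. Then $d\Theta=p^*\kappa$ with $\int_C\kappa=2\pi m$. The form $p^*\omega_C+d(y\Theta)$ is symplectic near the zero section and matches $d(e^t\alpha)$ near $\partial C$. For $\delta'\ll\delta\ll1$, define
\[
N=N(Y,C,m)=([0,\delta]\times Y)\cup\{y\leq\delta'\}\subset([0,\delta]\times Y)\cup E,
\]
with the corner rounded, and let $Y^\#$ be its upper boundary. Suppose that $C$ is a symplectic cap of $K$ in some cobordism, cylindrical near $K$, whose normal Euler number relative to the page framing is $-m$. By the symplectic neighborhood theorem, $Y\cup C$ then has arbitrarily thin neighborhoods of this form.

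Choose $m$ points of $C$ outside its collar, and let $K^\#\subset Y^\#$ consist of the circle fibers over them. Smoothing the nodes of the union of $C$ and the $m$ disk fibers gives a symplectic surface $S_N\subset N$ with boundary $-K\sqcup K^\#$. Let $P^\#$ be $P\cup C$ with disks around the $m$ points removed. Write $\tau_\partial$ for the product of the right-handed Dehn twists along all boundary components of a surface.

\begin{lemma}\label{lem:model}
The manifold $N$ is a strong cobordism, and $K^\#$ is the binding of a supporting open book $(P^\#,\phi\tau_\partial)$. The restrictions $H^1(N)\to H^1(Y)$ and $H^1(N)\to H^1(Y^\#)$ are surjective.
\end{lemma}

\begin{proof}
Put $b=(\int_C\omega_C+\int_K\alpha)/2\pi m>0$. This choice makes Stokes' condition hold, so $\omega_C-b\kappa$ has a primitive $\beta$ equal to $x\,d\sigma$ near $\partial C$. The forms
\[
e^t\alpha+b\,d\theta\qquad\text{and}\qquad p^*\beta+(y+b)\Theta
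\]
agree on the overlap, and define a primitive of the symplectic form off $C$. Its Liouville field $V$ satisfies $dt(V)=1+be^{-t}d\theta(R)>0$ on the collar and $dy(V)=y+b>0$ on $E$. We round the corner by a curve in the $(x,y)$-plane whose conormal is $c\,dx+dy$ with $0\leq c\leq1$. Then $V$ points out of $N$ along $Y^\#$. The Reeb field of $Y^\#$ is a positive multiple of $R$ on the collar part, of $c\,\partial_\sigma+\partial_\theta$ on the corner, and of the fiber rotation on the circle bundle.

Take a section of $E^*$ that is $1$ near $\partial C$ and has simple positive zeros at exactly the $m$ chosen points. Its argument, as a function on the circle bundle, extends $\theta$ to a fibration of $Y^\#\setminus K^\#$. The Reeb field is tangent to $K^\#$ and positively transverse to the fibers of this fibration, so we have a supporting open book. Over $C$, it is the usual horizontal open book of a circle bundle with Euler number $-m$. Its monodromy there is $\tau_\partial$, and on $P$ it is $\phi$.

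The group $H_2(N,Y)\cong\Z$ is generated by $C$, and $H^2(N,Y)\cong\Z$. The coboundary $H^1(Y)\to H^2(N,Y)$ is evaluation on $[K]=0$, so it vanishes. The coboundary $H^1(Y^\#)\to H^2(N,Y^\#)$ is dual to $H_2(Y^\#)\to H_2(N,Y)$. This map vanishes too, because classes from $Y^\#$ have zero intersection with $P\cup C$, whereas $C\cdot(P\cup C)=-m$.
\end{proof}

\begin{lemma}\label{lem:epsN}
For every rooted decoration, $\epsilon(N,S_N)=1$.
\end{lemma}

\begin{proof}
Write $\phi$ as a word in Dehn twists along homologically essential curves, and cancel the left-handed ones by Legendrian surgeries on pages. This gives a Weinstein cobordism $G$ from $Y$ to a Stein fillable manifold $Y_1$. It contains a cylinder from $K$ to a binding $K_1$, which we give the product decoration. Closed up with pages, the cylinder is null-homologous. So by \eqref{eq:shift}, its maps preserve the top grading in every $\Spinc$ structure. By elementary naturality, some $\fs_0\in\Spinc(G)$ has $F_{G,\fs_0}(\TT(\bK_1))=\TT(\bK)$. This $\fs_0$ restricts to the contact $\Spinc$ structures on both ends.

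Let $N_1=N(Y_1,C,m)$, with the same decorated surface as in $N$. Proposition~\ref{prop:fillable} gives $\epsilon(N_1,S_{N_1})=1$. By Lemma~\ref{lem:model}, a unique $\fs$ on $G\cup N_1$ extends $\fs_0$ and $\fk$. Its map sends $\TT(\bK_1^\#)$ to $\TT(\bK)\neq0$.

The handles of $G$ are attached away from the binding, so they can be attached to $Y^\#$ instead. This gives a diffeomorphism $G\cup N_1\cong N\cup G^\#$ of decorated link cobordisms. By Lemma~\ref{lem:model} again,
\[
F_{N,S_N,\fs|_N}\bigl(F_{G^\#,\fs|_{G^\#}}(\TT(\bK_1^\#))\bigr)=\TT(\bK).
\]
The inner class is non-zero, and it lies in the top grading for the same reason as before. So it is $\TT(\bK^\#)$.

It remains to see that $\fs|_N=\fk$. The two agree on $Y$. Since $H^2(N,Y)\cong\Z$ is detected by the closed surface $P\cup C$, it suffices to compare their Chern numbers on it. This surface is homologous to the corresponding one in $N_1$, where $\fs=\fk$. By \eqref{eq:adj}, both numbers are $\chi(P)+\chi(C)-m$.
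\end{proof}

\subsection{The general case}\label{ssec:general}

Call a mapping class \emph{positive} if it is a product of right-handed Dehn twists along non-separating curves. An open book with positive monodromy supports a Stein fillable contact structure \cite{Gir}.

\begin{lemma}\label{lem:positive}
Let $\phi$ be a mapping class of a surface $P'$ of genus $h\geq1$ with connected boundary, and let $m\geq2$. There is a surface $P^\#\supset P'$ with $m$ boundary components on which $\phi\tau_\partial$ is positive.
\end{lemma}

\begin{proof}
Let $\tau'$ be the right-handed twist along $\partial P'$. Let $\mu_0$ be the product of the twists along a chain of $2h$ curves filling $P'$, so that $\mu_0^{4h+2}=\tau'$. Since $\tau'$ is central in the mapping class group of $P'$, this relation shows that $\tau_a^{-1}\tau'$ is positive for every non-separating $a\subset P'$. Hence $\phi(\tau')^n$ is positive for some $n\geq1$.

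Choose a multiple $q$ of $m$ with $q\geq n(4h+2)$. Let $P^\#$ be the fiber surface of the torus link $T(m,q)$, which has $m$ components, and let $\mu$ be its monodromy. The weighted circle action on $z_1^m+z_2^q$ shows that $\mu^q=\tau_\partial$. The surface $P^\#$ is obtained from the fiber $P'$ of $T(2,2h+1)$ by plumbing positive Hopf bands. So $\mu$ is the product of $\mu_0$ and a positive class. Moving the $q$ copies of $\mu_0$ in $\mu^q$ to the left only conjugates the other factors. Thus $\tau_\partial=(\tau')^n\nu$ with $\nu$ positive, and $\phi\tau_\partial=\phi(\tau')^n\nu$ is positive.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bindings}]
Attach collars so that $S$ is cylindrical near its ends and $\alpha_\pm$ are normal for $K_\pm$. Let $(P,\phi)$ be the open book of $Y_-$. Let $e$ be the normal Euler number of $S$ relative to the page framings, and fix $j\geq0$ with $m=1+j-e\geq2$.

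Choose a connected surface $C_0$, whose boundary is $-K_+$ and one more circle, such that $P'=P\cup S\cup C_0$ has positive genus. The surface $P'$ is connected, because $S$ has no caps. Lemma~\ref{lem:positive} gives a surface $P^\#\supset P'$. Let $C$ be the union of $C_0$, of $P^\#\setminus P'$, and of $m$ disks filling $\partial P^\#$.

Let $N_+$ be the symplectic blow-up of $N(Y_+,C,1)$ at $j$ interior points of $C$, and identify $C$ with its proper transform. Put $Z=W\cup N_+$. Then $S\cup C$ is a connected symplectic cap of $K_-$ in $Z$, with normal Euler number $e-1-j=-m$. So $Z$ contains a thin copy $N_-$ of $N(Y_-,S\cup C,m)$, and we have two decompositions into strong cobordisms:
\[
W\cup_{Y_+}N_+=Z=N_-\cup_{Y^\#}W'.
\]
By Lemmas~\ref{lem:model} and \ref{lem:positive}, $Y^\#$ is Stein fillable.

Take the disk fibers of $N_+$ over the centers of the $m$ disks; we may assume that they meet $N_-$ in fibers. Let $S_Z$ be the union of $S\cup C$ with these fibers, with the nodes smoothed inside $N_-\cap N_+$. Then $S_Z\cap W=S$ and $S_Z\cap N_-=S_{N_-}$. Write $S_+=S_Z\cap N_+$ and $S'=S_Z\cap W'$; the latter consists of $m$ annuli. Each of the $m$ circles at the top of $S_Z$ is by itself a binding, by Lemma~\ref{lem:model} for $N(Y_+,C,1)$. So their union is null-homologous.

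Give $S_+$ a rooted decoration that matches the given one along $K_+$ and is a product on $S'$. The resulting decorations of $S_{N_-}$ and $S'$ are rooted. By Lemma~\ref{lem:model}, $\Spinc$ structures glue uniquely along both $Y_+$ and $Y^\#$. Hence
\[
F_{W,S}\circ F_{N_+,S_+}=F_{Z,S_Z}=F_{N_-,S_{N_-}}\circ F_{W',S'}.
\]
All four pieces have a binding at the negative end. Applying \eqref{eq:epsilon} to each gives
\[
\epsilon(W,S)\,\epsilon(N_+,S_+)=\epsilon(N_-,S_{N_-})\,\epsilon(W',S').
\]
The right side is $1$, by Lemma~\ref{lem:epsN} and Proposition~\ref{prop:fillable}. So $\epsilon(W,S)=1$.
\end{proof}

\section{Obstructions to Lagrangian cobordisms}\label{sec:obstr}

\subsection{Forgetting components}

For $\bK=\bT\cup\bB$, we use the variable $v$ for $\bT$ and a second variable $v'$ for $\bB$. We keep $u=0$. Let $\bO$ be a split unlink of small doubly pointed unknots, one through each $\w$-basepoint of $\bB$. Moving the $\z$-basepoints of $\bB$ next to its $\w$-basepoints turns a Heegaard diagram for $\bK$ into one for $\bT\sqcup\bO$. At $v'=1$ the moved points are invisible, so the two complexes and their transition maps coincide. Composing this identification with the maps of disks that fill $\bO$, each with one dividing arc, defines
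\[
\pi\colon\HFLm(\bK)\to\HFLm(\bT).
\]
These disk maps are the free destabilizations at the $\w$-basepoints of $\bB$.

\begin{lemma}\label{lem:piT}
If $\x$ is the distinguished generator of a BRAID diagram for $\bK$, then $\pi[\x]=\TT(\bT)$.
\end{lemma}

\begin{proof}
The monodromy enters the diagram only through the $\beta$-arcs on $P_0$. Isotope it, relative to the boundary and the marked points of $T$, until it is the identity on a disk that meets the boundary and contains the marked points of $B$. The result is a BRAID diagram for the split union of $\bT$ with unknots of self-linking number $-1$.

The two diagrams differ by an isotopy of the $\beta$-curves that is supported in $P_0$ and crosses only invisible basepoints. Such an isotopy takes $[\x]$ to $[\x]$. This is the isotopy invariance of \cite{HKM} and \cite[Section~3]{BVV}, whose proof uses only that the points $\w\subset P_{1/2}$ are blocked. Now apply elementary naturality for births.
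\end{proof}

The next lemma is a partial version of \cite[Theorem~C]{Zem}.

\begin{lemma}\label{lem:forget}
Let $\Sigma$ and $D$ be disjoint link cobordisms in $W$, where $\Sigma$ is decorated and $D$ has no caps. Then $D$ has a rooted decoration, with at least any prescribed number of basepoints on each boundary component, such that
\[
\pi\circ F_{W,\Sigma\cup D,\fs}=F_{W,\Sigma,\fs}\circ\pi\qquad\text{for all }\fs.
\]
\end{lemma}

\begin{proof}
Puncture each component of $D$ that misses $Y_-$, and drag the puncture to $Y_-$ along an arc. The resulting surface $D^\circ$ has a split unlink $O'$ added to its negative end, and each of its components meets both ends. So it has a Morse function whose only critical points are saddles. Choose finitely many gradient lines from top to bottom that meet every component of every regular level, as many times as we wish. Let $D^\circ_\w$ consist of thin strips around them.

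If a component of $O'$ meets several strips, split it by further saddles between the strips into unknots that meet one strip each. We include these saddles in $D^\circ$. Filling $O'$ by disks with one dividing arc recovers $D$, with a rooted decoration. The maps of these disks are among the free destabilizations that define $\pi$. So it suffices to prove the formula for $D^\circ$.

Let $\mathcal O$ consist of thin tubes along the gradient lines, with product decorations. We claim that
\begin{equation}\label{eq:tubes}
F_{W,\Sigma\cup D^\circ,\fs}|_{v'=1}\simeq F_{W,\Sigma\cup\mathcal O,\fs}|_{v'=1}
\end{equation}
under the identification of complexes above. Extend the Morse function over $W$, and decompose the cobordism into elementary pieces as in the construction of \cite{Zem}. There are two kinds of pieces.

In the first kind, $D^\circ$ is a product with the product decoration, and the piece is a $4$-dimensional handle attachment or a move on $\Sigma$. Both sides of \eqref{eq:tubes} are then given by the same formula on the same diagrams, because the diagrams differ only in invisible basepoints.

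In the second kind, the only change is a saddle of $D^\circ$. It lies in $D^\circ_\z$. Its feet are on distinct $\z$-arcs, since otherwise it would split off a circle meeting no strip. Its map is the type-$\z$ band map of \cite[Section~6]{Zem}. That map counts triangles in a triple whose two sets of attaching curves on one side differ by moving a curve across two $\z$-basepoints of the band. The input on that side is the top generator for the $\w$-grading. When those basepoints are invisible, this is the transition map between two diagrams for the same link, which is the map of the corresponding product piece of $\Sigma\cup\mathcal O$. This proves \eqref{eq:tubes}.

Finally, a tube filled in at its negative end is isotopic to a small disk at its positive end. So invariance and the composition law turn \eqref{eq:tubes} into the stated formula.
\end{proof}

\subsection{Blow-ups}

\begin{lemma}\label{lem:blowup}
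Let $\widetilde W$ be the symplectic blow-up of $W$ at a point of a decorated symplectic cobordism $\Sigma$, and let $\widetilde\Sigma$ be the proper transform. Then $F_{\widetilde W,\widetilde\Sigma}=F_{W,\Sigma}$ on $\HFLm$.
\end{lemma}

\begin{proof}
Isotope the decoration so that a small ball around the point meets $\Sigma$ in a disk with one dividing arc. The ball and its blow-up each determine an element of the group $\F[v]$ of the unknot, and the ball gives $1$. By the composition law, we need only show that the blow-up gives $1$ as well.

Let $E$ be the exceptional class. The proper transform of the disk closes up to $-E$, and $(-E)\cdot(-E)=-1=\langle c_1(\fk),-E\rangle$. So the element has Alexander grading $0$, by \eqref{eq:shift}. It is non-zero at $v=1$, by \cite[Theorem~C]{Zem} and the blow-up formula \cite{OS06}. Hence it is $1$.
\end{proof}

\subsection{Proofs of the functoriality and the obstruction}

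\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $D$ from Proposition~\ref{prop:divisor}, and put $K_\pm=T_\pm\cup B_\pm$. After a small isotopy, $D$ meets $\Sigma$ orthogonally with respect to $\omega$ \cite[Lemma~2.3]{Gom}. Blow up the intersection points. The proper transforms $\widetilde\Sigma$ and $\widetilde D$ are disjoint, and their union $S\subset\widetilde W$ is a symplectic cobordism without caps between the bindings $K_\pm$.

We may assume that each component of $T_\pm$ carries as many basepoints as we like. To see this, push fingers of $\Sigma_\w$ downward through a level near each end. This splits off two decorated cylinders, which preserve $\TT$ by elementary naturality, and leaves a rooted decoration between them. Decorate $\widetilde D$ as in Lemma~\ref{lem:forget}, with enough basepoints that $\bK_\pm$ have BRAID diagrams. Let $\x_\pm$ be their distinguished generators.

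By Theorem~\ref{thm:bindings}, $F_{\widetilde W,S}[\x_+]=[\x_-]$. By Lemma~\ref{lem:top}, this also holds with the two variables $v$ and $v'$. Applying $\pi$, and using Lemmas~\ref{lem:piT} and \ref{lem:forget}, we get
\[
F_{\widetilde W,\widetilde\Sigma}(\TT(\bT_+))=\TT(\bT_-).
\]
Lemma~\ref{lem:blowup} finishes the proof for $\HFLm$, and setting $v=0$ gives the statement for $\HFLh$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lag}]
Apply Theorem~\ref{thm:main} to the surface given by Lemma~\ref{lem:push}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:contact}]
Take $\gamma$ to be parallel to $\partial_t$ in the collars. The forms $e^t\alpha_\pm$ extend to a primitive of $\omega$ on a neighborhood of the union of $\gamma$ and the collars. By adding the differential of a function that is constant on each collar, we can make its Liouville field non-zero and tangent to $\gamma$ along $\gamma$. A small transverse unknot near the start of $\gamma$ then flows to $Y_+$, and sweeps out a symplectic annulus. Apply Theorem~\ref{thm:main} to this annulus with the product decoration, and then use \eqref{eq:reduce} and Lemma~\ref{lem:basic}.
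\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:grid}]
View $L$ in a compact piece $W$ of the symplectization of $S^3$. Let $\Sigma$ be its perturbation from Lemma~\ref{lem:push}, with a rooted decoration. The map $F_{W,\Sigma}$ is defined over $\F[u,v]$ and is homogeneous. At $u=1$ and $v=0$, it therefore gives a filtered chain map whose associated graded map is its reduction at $u=v=0$. By Theorem~\ref{thm:main}, the induced map on $\HFLh$ preserves the transverse invariant. Composing with the maps of Proposition~\ref{prop:bvv}, we obtain a filtered chain map $\Psi^+$ that sends $\lt_1^+(\G_+)$ to $\lt^+_1(\G_-)$.

The classes $\TT(\bT_\pm)\in\HFLm$ are non-zero by Lemma~\ref{lem:basic}, since $c(\xistd)\neq0$. So the degree of $\Psi^+$ is the difference of their bidegrees. The generator $\x^+$ has Maslov grading $\tb-r+1$ and Alexander grading $\frac12(\tb-r+|\Lambda|)$. With Chantraine's relations, this gives the stated shifts.

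A filtered chain map induces a morphism of spectral sequences. Suppose that it sends $\lt_i^+(\G_+)$ to $\lt_i^+(\G_-)$, and that $d^i$ kills the former. Then $d^i$ kills the latter, and the classes on the next page correspond. This proves the statement for $\Psi^+$ by induction.

Reflecting a grid diagram for $\Lambda$ across the antidiagonal gives a grid diagram for $-\Lambda$, and an isomorphism of filtered complexes that interchanges $\x^+$ and $\x^-$ \cite{OST}. So the same argument, applied to $L$ with the opposite orientation, gives $\Psi^-$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cob}]
Suppose that such a cobordism exists. The induction in the last proof shows that $n^\circ(\Lambda_+)\leq n^\circ(\Lambda_-)$. By Theorem~\ref{thm:grid}, $\lt_i^\circ(\Lambda_+)=0$ implies $\lt_i^\circ(\Lambda_-)=0$. So neither hypothesis can hold.
\end{proof}

\end{document}
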